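\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\dist}{\operatorname{dist}}
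\newcommand{\diag}{\operatorname{diag}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\hh}{\hat h}
\newcommand{\hu}{\hat u}
\newcommand{\hy}{\hat y}

\title{Lotka--Volterra dynamics with orthogonally invariant interactions:\\
Convergence to equilibrium up to the sharp threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Lotka--Volterra equations for $n$ species with a bi-orthogonally invariant interaction matrix, the basic example having independent $\cN(0,\sigma^2/n)$ entries. Statistical physics predicts that, up to the threshold $\sigma=\sqrt2$, the abundances settle at an equilibrium that does not depend on their initial values. Earlier proofs for this example require $\sigma<1/\sqrt2$. We prove the prediction for all $\sigma<\sqrt2$, with time tending to infinity at fixed large $n$. We obtain the truncated Gaussian law of the equilibrium and the exact mean interaction beyond which the population explodes. For $\sigma>\sqrt2$, we show that the composition of the community stays macroscopically far from every uninvadable equilibrium, on average over any fixed time interval.

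The proof places a long auxiliary run of Approximate Message Passing (AMP) in front of the dynamics, so that the equilibrium and the trajectory obey a joint state evolution. A second, linear AMP phase serves as a power method and controls the dynamics near the equilibrium for all time.
\end{abstract}

\section{Introduction}

Since the work of May \cite{May72}, large ecosystems have been modeled by drawing the interactions between species at random. The standard nonlinear model is the Lotka--Volterra system
\begin{equation}\label{eq:LVintro}
\frac{dx_i}{dt}=x_i\Big(1-x_i+\sum_{j=1}^n\Big(\frac{\mu}{n}+A_{ij}\Big)x_j\Big),\qquad i=1,\ldots,n,
\end{equation}
where the $A_{ij}$ are independent $\cN(0,\sigma^2/n)$ variables. For fixed $\sigma$, a positive fraction of the species goes extinct. The dynamics therefore select the submatrix of $A$ that governs their own stability, and classical random matrix theory does not apply directly. We refer to \cite{ABC+24} for a survey.

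The phase diagram of this model was derived non-rigorously by Opper and Diederich \cite{OD92} for the closely related replicator equation, and by Bunin \cite{Bun17} and Galla \cite{Gal18} for \eqref{eq:LVintro}. For $\sigma<\sqrt2$ and $\mu$ below an explicit value $\mu_c(\sigma)$, the abundances should converge to an equilibrium that is independent of the initial condition and has a truncated Gaussian empirical law. For $\mu>\mu_c(\sigma)$ they should diverge. For $\sigma>\sqrt2$ the equilibrium should lose its stability, giving way to persistent fluctuations \cite{RRB+23,AB24}.

The rigorous results known to us cover only part of the stable phase. If $\Id-(A+A^\top)/2$ is positive definite, then Volterra's entropy is a global Lyapunov function and there is a globally attracting equilibrium \cite{TA80}. For independent entries this criterion holds when $\sigma<1/\sqrt2$ and fails when $\sigma>1/\sqrt2$, as discussed in \cite{CMN23}. The law of the equilibrium was computed by AMP for symmetric interactions in \cite{AHMN24,Hac24}, and for elliptic interactions, which include independent entries, in \cite{GHN25}. These works assume the same positivity condition or a stronger one. To our knowledge, convergence in the range $1/\sqrt2<\sigma<\sqrt2$ has remained open, even with the limit $n\to\infty$ taken before $t\to\infty$.

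\subsection{Contributions}

We treat all bi-orthogonally invariant matrices $A$ of bounded norm, with $\sigma^2$ the mean squared singular value. Our results are as follows.

\begin{enumerate}
\item For every $\sigma<\sqrt2$ and $\mu<\mu_c(\sigma)$, with probability tending to one, the solution of \eqref{eq:LVintro} converges as $t\to\infty$ to an exact equilibrium. The initial condition may be any vector that is independent of $A$ and has entries bounded above and below. The limit does not depend on it, and has the predicted empirical law. For $\mu>\mu_c(\sigma)$ the solution blows up in finite time.

\item The threshold is sharp in the following sense. For $\sigma<\sqrt2$, the squared distance from the composition of the community to its limit has a time integral that is bounded uniformly in $n$. For $\sigma>\sqrt2$, the integrated squared distance to the set of all uninvadable equilibria grows at least linearly, over time intervals of any fixed length.
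\end{enumerate}

Our starting point is the treatment of spectral initialization by Zhong, Wang, and Fan \cite{ZWF24}, which builds on Mondelli and Venkataramanan \cite{MV21a,MV21b}. There, an eigenvector that depends on the data matrix is replaced by the output of $\tau$ auxiliary linear AMP steps, which act as a power method. These steps and the algorithm of interest form one longer iteration with a single state evolution, and $\tau\to\infty$ is taken after $n\to\infty$. We use this construction with the equilibrium in place of the eigenvector. We also use the power method itself, to bound the linearization around the equilibrium.

Several other ingredients have precedents. The iteration that produces the equilibrium is a version of those in \cite{AHMN24,GHN25}, and its convergence is shown as in Bolthausen \cite{Bol14}. Passing from a flow to AMP by time discretization follows \cite{CCM21}; for mean-field dynamics with symmetric invariant disorder, see \cite{FMWW26}. Following a state evolution argument by a local deterministic one is the strategy of \cite{CFM23,Cel24} for the TAP free energy. Our system has no free energy, and our local step is a small-gain argument in the sense of Zames \cite{Zam66}. The main new points are a Lyapunov inequality that holds along the trajectory although it is not available in the worst case (Lemma \ref{lem:drift}), and a basin of attraction whose size does not shrink with $n$ (Proposition \ref{prop:basin}).

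\paragraph{Notational conventions.}
For $u,v\in\RR^n$ we write $\la v\ra=n^{-1}\sum_i v_i$, $\la u,v\ra=\la uv\ra$, and $\|v\|^2=\la|v|^2\ra$. Products and functions of vectors are taken coordinatewise, scalars are identified with constant vectors, and $v=v_+-v_-$ with $v_\pm\ge0$. Distances and orthonormality in $\RR^n$ refer to this normalized norm. For matrices, $\|\cdot\|$ is the operator norm. For $c\in\RR^N$, $|c|$ is the Euclidean norm. $P_B$ is the projection onto the coordinates in $B$. For $a\ge0$ and $b>0$ we set $\ell(a,b)=a\log(a/b)-a+b$, which satisfies
\begin{equation}\label{eq:ell}
\ell(a,b)\ge\frac{(a-b)^2}{2\max(a,b)},
\end{equation}
and we write $\KL(u\|v)=\la\ell(u,v)\ra$. An event holds w.h.p.\ if its probability tends to one as $n\to\infty$.

\section{Lotka--Volterra dynamics with invariant interactions}

In vector notation, the system is
\begin{equation}\label{eq:LV}
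\frac{dx}{dt}=x\big(1-x+Ax+\mu\la x\ra\big).
\end{equation}

\paragraph{Composition and biomass.}
Let $m=\la x\ra$ and $y=x/m$, so that $y$ lies in $\cS=\{y\ge0:\la y\ra=1\}$. Introduce the clock $s=\int_0^t m$, and set
\[F(y)=(A-\Id)y,\qquad \pi(y)=\la y,F(y)\ra.\]
By a classical change of variables (see \cite{HS98}), \eqref{eq:LV} is equivalent to
\begin{align}
\frac{dy}{ds}&=y\big(F(y)-\pi(y)\big),\label{eq:rep}\\
\frac{dm}{ds}&=1+\big(\mu+\pi(y)\big)m,\qquad \frac{dt}{ds}=\frac1m.\label{eq:mass}
\end{align}
The replicator equation \eqref{eq:rep} does not involve $\mu$. The solutions $y(s)$ and $m(s)$ exist and are positive for all $s\ge0$.

\paragraph{Equilibria.}
An equilibrium is \emph{uninvadable} if no absent species has a positive growth rate. For \eqref{eq:LV} this means $x=(1+\mu\la x\ra+Ax)_+$. For every $\mu$, the composition of such an equilibrium belongs to
\[\cE=\{y\in\cS:\ y=(\kappa+Ay)_+\text{ for some }\kappa\in\RR\},\]
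which is the set of uninvadable equilibria of \eqref{eq:rep}.

\paragraph{State evolution fixed point.}
For $Z\sim\cN(0,1)$, let $\omega_0(\delta)=\PP(\delta+Z>0)$ and $\omega_k(\delta)=\EE(\delta+Z)_+^k$ for $k=1,2$. Gaussian integration by parts gives $\omega_2=\omega_0+\delta\omega_1$. The function $\omega_2$ increases from $0$ to $\infty$, with $\omega_2(0)=1/2$. Hence
\begin{equation}\label{eq:delta}
\sigma^2\omega_2(\delta)=1
\end{equation}
has a unique root $\delta$, which is positive for $\sigma<\sqrt2$ and negative for $\sigma>\sqrt2$. For $\sigma<\sqrt2$ define
\begin{equation}\label{eq:params}
H=1+\frac Z\delta,\qquad q=\EE H_+^2=\frac1{\sigma^2\delta^2},\qquad \phi=\PP(H>0),\qquad \mu_c=\frac1{\EE H_+},\qquad \rho=\sigma\sqrt\phi.
\end{equation}
Then $H\sim\cN(1,\sigma^2q)$, and $\rho^2=\omega_0(\delta)/\omega_2(\delta)<1$.

\medskip
We work under the following assumptions.

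\begin{assumption}\label{ass:A}
$A=O^\top\Lambda Q\in\RR^{n\times n}$ with $\Lambda=\diag(\lambda)$, where
\begin{enumerate}[label=(\alph*)]
\item $O$, $Q$, and $\lambda$ are independent, and $O,Q$ are Haar orthogonal matrices;
\item for constants $\sigma>0$ and $L\ge\max(1,\sigma)$, we have $\la\lambda^2\ra\to\sigma^2$ in probability and $\max_i|\lambda_i|\le L$ w.h.p.
\end{enumerate}
\end{assumption}

\begin{assumption}\label{ass:init}
$x(0)$ is independent of $(O,Q,\lambda)$, and its entries lie in $[1/K,K]$ for a constant $K\geq1$.
\end{assumption}

Assumption \ref{ass:A} holds for independent $\cN(0,\sigma^2/n)$ entries. It also holds for $\sigma$ times a Haar orthogonal matrix, and for products of finitely many independent matrices of these types.

\section{The phase diagram}

\begin{theorem}\label{thm:stable}
Suppose Assumptions \ref{ass:A} and \ref{ass:init} hold with $\sigma<\sqrt2$. There is a vector $x^*\in\RR^n$, depending only on $A$, with the following properties.
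\begin{enumerate}[label=(\alph*)]
\item W.h.p.\ $x^*=(1+Ax^*)_+$. The empirical law of the entries of $1+Ax^*$ converges in probability, in Wasserstein-2 distance, to the law of $H$.
\item Let $y^*=x^*/\la x^*\ra$. For a constant $C=C(\sigma,L,K)$, w.h.p.
\[\lim_{s\to\infty}y(s)=y^*\qquad\text{and}\qquad\int_0^\infty\|y(s)-y^*\|^2\,ds\le C.\]
\item If $\mu<\mu_c$, then w.h.p.\ the solution of \eqref{eq:LV} exists for all $t\ge0$ and
\[\lim_{t\to\infty}x(t)=\frac{x^*}{1-\mu\la x^*\ra}.\]
If $\mu>\mu_c$, then w.h.p.\ it blows up in finite time.
\end{enumerate}
\end{theorem}

For $\mu<\mu_c$, the fraction of surviving species thus tends to $\phi$, and the empirical law of the final abundances tends to that of $H_+/(1-\mu/\mu_c)$. These are the predictions of \cite{Bun17,Gal18}. At $\sigma=1$, for instance, $\delta\approx0.47$ and $\phi\approx0.68$.

\begin{theorem}\label{thm:unstable}
Suppose Assumptions \ref{ass:A} and \ref{ass:init} hold with $\sigma>\sqrt2$. There is $c=c(\sigma,L)>0$ such that, for every fixed $T>0$, w.h.p.
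\[\int_0^T\dist\big(y(s),\cE\big)^2\,ds\ge cT.\]
\end{theorem}

\begin{remark}
The limits in Theorem \ref{thm:stable}(b--c) are taken at fixed $n$, and hold in every coordinate. For each $n$, the event of high probability depends on the initial condition. We do not claim that $x^*$ attracts all positive initial conditions simultaneously, although Proposition \ref{prop:basin} shows this for an entropy neighborhood of fixed radius. Theorem \ref{thm:unstable} concerns fixed $T$, and does not describe times that grow with $n$.
\end{remark}

\subsection{Proof idea}

The proofs are given in Appendices \ref{app:SE}--\ref{app:aux}. Suppose that a bounded number of vectors is produced by repeatedly multiplying by $A$, never by $A^\top$, and applying arbitrary functions. Then $A$ acts on their span approximately as $\sigma$ times an isometry into a space of Gaussian variables, with no Onsager correction. Lemma \ref{lem:SE} proves this form of state evolution. Its error probability is exponentially small, at a rate that does not depend on the number of steps.

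In the first phase we run $u_{j+1}=(1+Au_j)_+$ for $\tau$ steps. Since $\rho<1$, this gives an approximate equilibrium. We continue the iteration in two different ways.

The first continuation is a discretization of the flow \eqref{eq:rep}. It shows that the equilibrium and the trajectory are mapped by $A$ to jointly Gaussian vectors. Along the flow,
\[\frac{d}{ds}\KL(y^*\|y)=\la y-y^*,F(y)\ra.\]
A worst-case bound on the right side involves the symmetric part of $A$. Even on a fixed set of $\phi n$ species, its top eigenvalue in the Gaussian model is about $\sqrt2\rho$, which exceeds $1$ near the threshold. Joint Gaussianity replaces this constant by $\rho$. The entropy then decreases, and becomes small after a time that does not depend on $n$.

The second continuation is the linear iteration $v_{j+1}=DAv_j$, where the diagonal matrix $D$ is the frequency response of the surviving species. This is the quantity in the linear stability calculation of \cite{OD92}. State evolution shows that each step contracts by about $\rho$. Starting from a random vector and using the exponential error bound, we convert this into a bound on $\|(DA)^k\|$. Near the equilibrium, all but a small fraction of the species respond almost linearly. The remaining species may behave nonlinearly, but the entropy bounds their response, and any small set of species feeds back only weakly on itself. This gives both an exact equilibrium and convergence to it.

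\section{Conclusion}

For independent Gaussian interactions, the Lotka--Volterra dynamics converge throughout the predicted stable phase. The boundaries $\sigma=\sqrt2$ and $\mu=\mu_c$ are the same for all bi-orthogonally invariant ensembles of bounded norm, and depend on the singular values only through their mean square.

Our argument does not cover the boundaries themselves, non-Gaussian independent entries, or correlations between $A_{ij}$ and $A_{ji}$. For correlation $\gamma$ the predicted threshold is $\sqrt2/(1+\gamma)$ \cite{Bun17}, and the state evolution acquires a memory term. A description of the fluctuating phase $\sigma>\sqrt2$ also remains open.

\appendix

\section{State evolution for adaptive queries}\label{app:SE}

By conditioning and passing to subsequences, we may take $\lambda$ and $x(0)$ to be deterministic, with $\|A\|\le L$ and $\la\lambda^2\ra\to\sigma^2$. The entries of $y(0)$ lie in $[K^{-2},K^2]$. This appendix applies to every $\sigma>0$.

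\begin{definition}
A \emph{query sequence} of length $N$ is a sequence $v_1,\ldots,v_N\in\RR^n$ in which $v_1$ is deterministic and each $v_j$ is a Borel function of $Av_1,\ldots,Av_{j-1}$.

Given $A$, a subspace $\cV\subset\RR^n$ is \emph{$\eps$-Gaussian} if there is an auxiliary probability space, with expectation $\sE$, that carries a uniform index $I\in\{1,\ldots,n\}$ and centered jointly Gaussian variables $(G_v)_{v\in\cV}$, linear in $v$, such that
\[\sE\,G_vG_w=\sigma^2\la v,w\ra,\qquad \sE\big((Av)_I-G_v\big)^2\le\eps^2\|v\|^2\qquad(v,w\in\cV).\]
On this space we identify $u\in\RR^n$ with the variable $u_I$, and write $\|\cdot\|$ also for the $L^2$ norm.
\end{definition}

A concatenation of query sequences is a query sequence, and a subspace of an $\eps$-Gaussian subspace is $\eps$-Gaussian. The next lemma uses the Haar conditioning method of \cite{RSF19,Tak20,Fan22}.

\begin{lemma}\label{lem:SE}
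Consider a query sequence of length $N$. On an enlarged probability space, there are independent $\cN(0,\Id_n)$ vectors $z_1,z_1',\ldots,z_N,z_N'$ and orthonormal vectors $e_1,\ldots,e_N$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $e_{j+1}$ is measurable with respect to $\cG_j=\sigma(z_i,z_i':i\le j)$, and $\cV=\operatorname{span}(e_1,\ldots,e_N)$ contains all the queries.
\item For $\eps\in(0,1)$ and $n\ge n_0(N,\eps)$, with probability at least $1-e^{-c_0n\eps^2}$, the space $\cV$ is $\eps$-Gaussian and
\[\Big\|A\sum_jc_je_j-\sigma\sum_jc_jz_j\Big\|\le\eps|c|\qquad\text{for all }c\in\RR^N.\]
\end{enumerate}
Here $c_0>0$ depends only on $(\sigma,L)$, and $n_0$ does not depend on the query sequence.
\end{lemma}

\begin{proof}
Obtain $e_1,\ldots,e_N$ from the queries by Gram--Schmidt. If $v_j$ lies in the span of $e_1,\ldots,e_{j-1}$, let $e_j$ be a measurably chosen unit vector orthogonal to them. Then $e_j$ is a function of $Ae_1,\ldots,Ae_{j-1}$. Put $g_j=Qe_j$, let $(\tilde g_j)$ be the Gram--Schmidt orthonormalization of $(\Lambda g_j)$, and put $o_j=O^\top\tilde g_j$. These are almost surely well defined for large $n$, since $\Lambda$ has rank at least $n\sigma^2/(2L^2)$.

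Given $(g_i,o_i)_{i<j}$, the matrices $Q$ and $O$ are independent and uniform subject to $Qe_i=g_i$ and $O^\top\tilde g_i=o_i$ for $i<j$. Hence $g_j$ is conditionally uniform among unit vectors orthogonal to $g_1,\ldots,g_{j-1}$. Given $g_j$ as well, $o_j$ is uniform among unit vectors orthogonal to $o_1,\ldots,o_{j-1}$. So $(g_j)$ and $(o_j)$ are independent uniform frames. Adding independent randomness, we realize them as the Gram--Schmidt orthonormalizations of independent Gaussian vectors $(z_j')$ and $(z_j)$. This gives (a).

Let $E,\mathbf Z,\mathbf Z'$ be the matrices with columns $e_j,z_j,z_j'$. For an $n\times N$ matrix $X$, let $R(X)$ be upper triangular with positive diagonal and $R(X)^\top R(X)=X^\top X/n$. By construction,
\begin{equation}\label{eq:AE}
AE=\mathbf Z\,R(\mathbf Z)^{-1}R(\Lambda\mathbf Z')R(\mathbf Z')^{-1}.
\end{equation}
Apply the Hanson--Wright inequality \cite{RV13} along a $\frac12$-net of the Frobenius unit sphere, which has at most $5^{N^2}$ points. For fixed $a\in(0,1)$ and large $n$, with probability at least $1-e^{-cna^2}$, the three Gram matrices in \eqref{eq:AE} are within $a$ of $\Id$, $\sigma^2\Id$, and $\Id$ in Frobenius norm. Here $c$ depends only on $L$.

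If $\Id+X$ is the Cholesky factor of $\Id+Y$, then $X+X^\top=Y-X^\top X$. As $X$ is triangular, $\sqrt2\|X\|_F\le\|Y\|_F+\|X\|_F^2$. By continuity along the segment from $0$ to $Y$, we get $\|X\|_F\le2\|Y\|_F$ whenever $\|Y\|_F\le1/4$. For $a$ a small multiple of $\eps$, depending only on $(\sigma,L)$, \eqref{eq:AE} now gives $\|AEc-\sigma\mathbf Zc\|\le\eps|c|/2$ for all $c$.

Finally, let $W$ be the Wasserstein-2 distance between the empirical law of the rows of $\mathbf Z$ and $\cN(0,\Id_N)$. It is an $n^{-1/2}$-Lipschitz function of $\mathbf Z$, and $\EE W\to0$. By Gaussian concentration, $\sigma W\le\eps/2$ with probability at least $1-e^{-cn\eps^2}$. Couple the row of $\mathbf Z$ with index $I$ optimally to $\Gamma\sim\cN(0,\Id_N)$, and set $G_{Ec}=\sigma c^\top\Gamma$. This proves (b).
\end{proof}

\begin{lemma}\label{lem:sparse}
For $k\ge1$ and $a>0$ there is $\beta=\beta(k,a,\sigma,L)\in(0,1)$ with the following property. Let $D$ be a complex diagonal matrix with $\|D\|\le1$ that is a function of the answers to a query sequence of any fixed length. Then w.h.p.
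\[\|P_BA(DA)^jP_B\|\le a\qquad\text{for all }0\le j<k\text{ and }|B|\le\beta n.\]
\end{lemma}

\begin{proof}
If $\cV$ is $\eps$-Gaussian and $|B|\le\beta n$, then Cauchy--Schwarz and $\sE G_v^4=3\sigma^4\|v\|^4$ give
\begin{equation}\label{eq:deloc}
\|P_BAv\|\le\big(\eps+\sigma(3\beta)^{1/4}\big)\|v\|
\end{equation}
for $v\in\cV$, and hence for $v\in\cV+\mathrm i\cV$. For each support of size $\lfloor\beta n\rfloor$, choose a $\frac12$-net of the real unit vectors on that support. The total number of net points is at most $\exp(n\beta\log(5e/\beta))$. For each net point $v$, append the real and imaginary parts of $(DA)^jv$, $0\le j<k$, to the given queries.

If $\beta\log(5e/\beta)<c_0\eps^2$, then by Lemma \ref{lem:SE} and a union bound, w.h.p.\ all the resulting spans are $\eps$-Gaussian. Apply \eqref{eq:deloc} to $(DA)^jv$. Passing from the net to the real sphere and then to the complex sphere costs a factor of at most $4$. The norm in question is thus at most $4L^k(\eps+\sigma(3\beta)^{1/4})$. Choose $\eps$ and then $\beta$ small.
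\end{proof}

The flow is not globally Lipschitz, so we use relative entropy to approximate it by a query sequence.

\begin{lemma}\label{lem:flow}
For each $T>0$ there is $b=b(T,\sigma,L,K)$ such that w.h.p.\ $\int_0^T\|y(s)\|^2ds\le b$. For each $\eps>0$ there is a query sequence, of length independent of $n$, whose span $\cV$ satisfies w.h.p.
\[\int_0^T\dist(y(s),\cV)^2\,ds\le\eps^2.\]
\end{lemma}

\begin{proof}
\emph{A quadratic bound.} By Lemma \ref{lem:sparse}, w.h.p.\ $\|P_BAP_B\|\le1/8$ for all $|B|\le\beta n$, for some constant $\beta$. Let $y,y'\in\cS$ be positive, $v=y-y'$, and $B=\{i:\max(y_i,y_i')>2/\beta\}$. Markov's inequality gives $|B|\le\beta n$, and \eqref{eq:ell} gives $\|P_{B^c}v\|^2\le(4/\beta)\KL(y'\|y)$. Splitting $v$ over $B$ and $B^c$, we obtain
\begin{equation}\label{eq:quad}
\la v,Av\ra\le\tfrac14\|v\|^2+9L^2\|P_{B^c}v\|^2\le\tfrac14\|v\|^2+C\,\KL(y'\|y).
\end{equation}
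Taking $y'=1$ and $y=y(s)$,
\[\frac d{ds}\KL(1\|y)=\la v,(A-\Id)v\ra+\la v,(A-\Id)1\ra\le-\tfrac12\|v\|^2+C\,\KL(1\|y)+(L+1)^2.\]
Gronwall's inequality proves the first claim.

\emph{The discretized flow.} Fix $M\ge1$ and a step size $\theta$, and let $s_k=k\theta$. On $[s_k,s_{k+1})$, let $f$ be the vector $A\hy(s_k)$ with its entries clipped to $[-M\|\hy(s_k)\|,M\|\hy(s_k)\|]$. Define $\hy\in\cS$ by $\hy(0)=y(0)$ and
\[\frac{d\hy}{ds}=\hy\hat g,\qquad \hat g=f-\hy-\la\hy,f-\hy\ra.\]
The vectors $\hy(s_k)$ with $s_k\le T$ form a query sequence. Let $\cV$ be its span, which is $\eps'$-Gaussian w.h.p.\ for any fixed $\eps'$.

Put $b'=2b+3$ and $\Gamma=2K^2\exp(4M\sqrt{Tb'})$. Let $T'\le T$ be the largest time such that $\int_0^{T'}\|\hy\|^2\le b'$ and $\|\hy\|_\infty\le\Gamma$ on $[0,T']$. Up to time $T'$, the derivative of $\hy$ is bounded by a constant $C_M$ that does not depend on $\theta$. Take $\theta\le1/C_M$. Since $\|\hy\|\ge1$, for $s\in[s_k,s_{k+1})\cap[0,T']$ we have
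\[\|\hy(s)-\hy(s_k)\|\le C_M\theta,\qquad \|\hy(s_k)\|\le2\|\hy(s)\|.\]
At a largest coordinate of $\hy$ we have $\hat g_i\le2\|f\|_\infty\le4M\|\hy\|$, because $\|\hy\|^2\le\|\hy\|_\infty$. Hence $\|\hy\|_\infty\le\Gamma/2$ on $[0,T']$. Also, the Gaussian tail bound $\EE(|\sigma Z|-M)_+^2\le\sigma^2e^{-M^2/2\sigma^2}$ gives
\begin{equation}\label{eq:cliperr}
\|A\hy-f\|\le LC_M\theta+2\big(\eps'+\sigma e^{-M^2/4\sigma^2}\big)\|\hy\|.
\end{equation}

\emph{Comparison.} Let $v=y-\hy$. Differentiating and using $\la v\ra=0$,
\[\frac d{ds}\KL(\hy\|y)=\la\hat g,\ell(\hy,y)\ra+\la v,(A-\Id)v\ra+\la v,A\hy-f\ra.\]
Since $\ell\ge0$ and $\hat g\le4M\|\hy\|+\|\hy\|^2$, \eqref{eq:quad} bounds the right side by
\[\big(4M\|\hy\|+\|\hy\|^2+C\big)\KL(\hy\|y)-\tfrac12\|v\|^2+\|A\hy-f\|^2.\]
Gronwall's inequality and \eqref{eq:cliperr} yield
\[\int_0^{T'}\|v\|^2\le e^{C'M}\big(e^{-M^2/2\sigma^2}+\eps'^2+C_M^2\theta^2\big),\]
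where $C'$ does not depend on $(M,\theta,\eps')$. Choose $M$ large, and then $\theta$ and $\eps'$ small, so that the right side is at most $\min(1,\eps^2/4)$ and $TC_M^2\theta^2\le\eps^2/4$. Then $\int_0^{T'}\|\hy\|^2\le2b+2<b'$. Both constraints defining $T'$ are strict, so $T'=T$. The claim follows from $\dist(y(s),\cV)\le\|v(s)\|+C_M\theta$.
\end{proof}

\section{Proof for the stable phase}\label{app:stable}

Throughout this appendix $\sigma<\sqrt2$. Constants depend only on $(\sigma,L)$ unless stated otherwise. In particular, they do not depend on the length $\tau$ of the first phase.

\subsection{Phase I: approximating the equilibrium}

Define the query sequence
\[u_0=\sqrt q,\qquad h_j=1+Au_j,\qquad u_{j+1}=(h_j)_+,\]
and write $\hu=u_\tau$ and $\hh=h_\tau$.

\begin{lemma}\label{lem:phase1}
For each fixed $\tau$, we have $\|\hu\|^2\to q$ in probability, and the empirical law of $\hh$ converges in probability to the law of $H$ in Wasserstein-2 distance. Moreover, $\|\hu-\hh_+\|\le3\sqrt q\,\rho^\tau$ w.h.p.
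\end{lemma}

\begin{proof}
By Lemma \ref{lem:SE}, the span of $u_0,\ldots,u_\tau$ is $o(1)$-Gaussian w.h.p. Suppose $\|u_j\|^2\to q$, as holds for $j=0$. The variable $H_j=1+\sqrt q\,G_{u_j}/\|u_j\|$ has the law of $H$, and $\|h_j-H_j\|\to0$. Hence $\|u_{j+1}\|^2\to\EE H_+^2=q$. This proves the first two claims. By Lemma \ref{lem:gauss}(b), for $j<\tau$,
\[\|u_{j+2}-u_{j+1}\|\le\sqrt\phi\,\|H_{j+1}-H_j\|+o(1)=\rho\|u_{j+1}-u_j\|+o(1).\]
The last claim follows from $\|u_1-u_0\|\le2\sqrt q+o(1)$.
\end{proof}

Suppose $\cV\ni\hu$ is $\eps$-Gaussian and $|\|\hu\|^2-q|\le\eps$, with $\eps$ small. We then realize $H$ on the auxiliary space by
\begin{equation}\label{eq:H}
H=1+\sqrt q\,G_{\hu}/\|\hu\|,\qquad\text{so that}\qquad\|\hh-H\|\le C\eps.
\end{equation}

\subsection{Phase II: linear AMP}

For $\eta\in(0,1)$ and $\nu\in\RR$, let
\[D_\nu=\diag\Big(\one\{\eta\le\hh\le1/\eta\}\,\frac{\hh}{\mathrm i\nu+\hh}\Big).\]

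\begin{lemma}\label{lem:linear}
There are constants $k$, $C_*\ge1$, and $\beta>0$ such that, for each fixed $\tau$ and $\eta$, w.h.p.\ the following hold for all $\nu\in\RR$ and all $|B|\le\beta n$:
\[\|(D_\nu A)^k\|\le\tfrac12,\qquad\|(\Id-D_\nu A)^{-1}\|\le C_*,\qquad\|P_BA(\Id-D_\nu A)^{-1}P_B\|\le\tfrac14.\]
\end{lemma}

\begin{proof}
\emph{One step.} In the setting of \eqref{eq:H}, let $p$ be the auxiliary probability of $\{\hh>0\ge H\}$. This event implies $|H|\le|\hh-H|$, so $p\to0$ as $\eps\to0$. By Lemma \ref{lem:gauss}(a), for $v\in\cV$,
\[\|\one\{\hh>0\}Av\|\le\eps\|v\|+\|\one\{H>0\}G_v\|+\|\one\{\hh>0\ge H\}G_v\|\le\big(\eps+\rho+\sigma(3p)^{1/4}\big)\|v\|.\]
Fix $\eps$ so small that this factor is at most $\rho_1=(1+\rho)/2$. The bound extends to $\cV+\mathrm i\cV$.

\emph{The power method.} Fix $\nu$ and $k$, and put $D=D_\nu$. For a deterministic $v\in\RR^n$, append the real and imaginary parts of $(DA)^jv$, $0\le j<k$, to $u_0,\ldots,u_\tau$. The event $\Omega=\{|\|\hu\|^2-q|\le\eps\}$ holds w.h.p.\ and does not involve $v$. Since $|D_{ii}|\le\one\{\hh_i>0\}$, Lemma \ref{lem:SE} shows that the probability that $\Omega$ holds but
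\begin{equation}\label{eq:power}
\|(DA)^jv\|\le\rho_1^j\|v\|\quad\text{for all }j\le k
\end{equation}
fails is at most $e^{-c_0n\eps^2}$. By Fubini's theorem and Markov's inequality, w.h.p.\ the set of $v$ violating \eqref{eq:power} has standard Gaussian measure at most $e^{-c_0n\eps^2/2}$.

Put $a=\min(1,\sqrt{c_0}\,\eps)/2$. For any unit vector $w\in\RR^n$, the set $\{v:|\la v,w\ra|\ge a,\ \|v\|\le2\}$ has Gaussian measure at least $e^{-na^2/2-o(n)}-e^{-n/2}$. It therefore contains a vector satisfying \eqref{eq:power}. Let $w$ be a top right singular vector of $(DA)^j$, viewed as a real-linear map from $\RR^n$ to $\mathbb C^n$. The norm of this map is then at most $2\rho_1^j/a$. Passing to complex inputs,
\[\|(DA)^j\|\le C_1\rho_1^j\quad\text{for all }j\le k,\qquad C_1=4/a.\]
The constant $C_1$ does not depend on $k$, $\tau$, $\eta$, or $\nu$.

\emph{The resolvent.} Put $C_2=2C_1/(1-\rho_1)$, and choose $k$ so that $LC_1C_2\rho_1^k\le1/16$. Then $\|(DA)^k\|\le1/4$, and $R=(\Id-DA)^{-1}$ satisfies
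\[R=\sum_{j<k}(DA)^j+(DA)^kR,\qquad\|R\|\le C_2.\]
Take $\beta$ from Lemma \ref{lem:sparse}, applied with tolerance $1/(16k)$. Then w.h.p.\ $\|P_BARP_B\|\le1/8$ for all $|B|\le\beta n$.

Finally, $\nu\mapsto D_\nu$ is $\eta^{-1}$-Lipschitz, and $\|D_\nu\|\le1/(\eta|\nu|)$. A finite set of frequencies, independent of $n$, thus approximates every $D_\nu$ to any prescribed accuracy. The resolvent identity extends the bounds to all $\nu$, with $C_*=2C_2$.
\end{proof}

From now on, fix $\eta$ so that $\PP(|H|\notin[\eta,1/\eta])<\beta/2$. By Lemma \ref{lem:phase1}, the set
\[B_0=\{i:|\hh_i|\notin[\eta,1/\eta]\}\]
has size at most $\beta n/2$ w.h.p. On $L^2([0,T];\RR^n)$, with norm $\|\xi\|_T^2=\int_0^T\|\xi(t)\|^2dt$, define the filter
\[(\cL\xi)_i(t)=\one\{\eta\le\hh_i\le1/\eta\}\int_0^t\hh_ie^{-\hh_i(t-t')}\xi_i(t')\,dt'.\]
It is a contraction in each coordinate.

\begin{lemma}\label{lem:gain}
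Let $c_*=1/(10LC_*^2)$, and work on the event of Lemma \ref{lem:linear}. Suppose $d=\cL Ad+f+r$ in $L^2([0,T];\RR^n)$, where $f$ is supported on a set $B$ of at most $\beta n$ coordinates, and
\[\|f\|_T\le2\|P_BAd\|_T+a,\qquad\|r\|_T\le c_*\|d\|_T+a.\]
Then $\|d\|_T\le14LC_*^2\,a$. The same holds for vectors in $\RR^n$, with $D_0$ in place of $\cL$.
\end{lemma}

\begin{proof}
On the whole time axis, the filter is the Fourier multiplier $D_\nu$. By causality, $(\cL A)^j$ is the compression to $[0,T]$ of the multiplier $(D_\nu A)^j$. By Plancherel's theorem and Lemma \ref{lem:linear}, the series $R=\sum_{j\ge0}(\cL A)^j$ converges, inverts $\Id-\cL A$, and satisfies $\|R\|\le C_*$ and $\|P_BARP_B\|\le1/4$. Hence $d=R(f+r)$, and
\[\|f\|_T\le\tfrac12\|f\|_T+2LC_*\|r\|_T+a.\]
It follows that $\|d\|_T\le5LC_*^2\|r\|_T+2C_*a\le\frac12\|d\|_T+7LC_*^2a$. The proof for $D_0$ is the same.
\end{proof}

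\subsection{The exact equilibrium and its basin}

\begin{proposition}\label{prop:exist}
For each sufficiently large fixed $\tau$, w.h.p.\ there is $h^*\in\RR^n$ with $h^*=1+Ah^*_+$ and $\|h^*-\hh\|\le C\rho^\tau$.
\end{proposition}

\begin{proof}
Let $\Psi(h)=h-1-Ah_+$. Take $h,h'$ in the closed ball of radius $r_0=\eta\sqrt\beta/2$ around $\hh$. The set
\[B=B_0\cup\{i:|h_i-\hh_i|\ge\eta\}\cup\{i:|h_i'-\hh_i|\ge\eta\}\]
has size at most $\beta n$. Put $d=h_+-h_+'$ and $e=\Psi(h)-\Psi(h')$, so that $h-h'=Ad+e$. The vector $f=d-D_0(h-h')$ vanishes outside $B$ and satisfies $|f|\le|h-h'|$. Thus
\[d=D_0Ad+f+D_0e,\qquad\|f\|\le\|P_BAd\|+\|e\|.\]
Lemma \ref{lem:gain} gives $\|d\|\le C\|e\|$, and hence $\|h-h'\|\le C_3\|\Psi(h)-\Psi(h')\|$ for a constant $C_3$.

By invariance of domain, $\Psi$ maps the open ball to an open set. The image of its boundary is at distance at least $r_0/C_3$ from $\Psi(\hh)$. The image therefore contains the open ball of radius $r_0/C_3$ around $\Psi(\hh)$. Since $\|\Psi(\hh)\|=\|A(\hu-\hh_+)\|\le3L\sqrt q\,\rho^\tau$, this ball contains $0$ when $\tau$ is large.
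\end{proof}

Until the end of the proof of Theorem \ref{thm:stable}, we write
\[x^*=h^*_+,\qquad g=h^*_-,\qquad m^*=\la x^*\ra,\qquad y^*=x^*/m^*.\]
Then $(A-\Id)x^*=-1-g$, $x^*g=0$, and $\pi(y^*)=-1/m^*$. For large $\tau$, w.h.p.\ $m^*$ and $\|x^*\|$ lie between positive constants.

\begin{proposition}\label{prop:basin}
There are constants $\eps_0,C>0$ such that, for each sufficiently large fixed $\tau$, the following holds w.h.p. Every solution of \eqref{eq:rep} started from a positive $y_0\in\cS$ with $\KL(y^*\|y_0)\le\eps_0$ converges to $y^*$, and satisfies $\int_0^\infty\|y-y^*\|^2ds\le C$.
\end{proposition}

\begin{proof}
Let $x(t)$ solve \eqref{eq:LV} with $\mu=0$ and $x(0)=m^*y_0$. Put $d=x-x^*$, $\xi=Ad$, and $V_i=\ell(x_i^*,x_i)$. Then $\la V(0)\ra\le m^*\eps_0$, and
\[\dot x_i=x_i(\xi_i-d_i-g_i),\qquad\dot V_i=d_i\xi_i-d_i^2-x_ig_i.\]
We write $\|\cdot\|_T$ also for the $L^2([0,T])$ norm of a scalar function. For $T$ in the interval of existence, integration gives
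\begin{equation}\label{eq:passive}
V_i(T)+\tfrac12\|d_i\|_T^2\le V_i(0)+\tfrac12\|\xi_i\|_T^2.
\end{equation}

Set $\zeta=c_*\eta/(4L)$, so that $\zeta\le\eta/2$. By \eqref{eq:ell}, there is $\zeta'>0$ such that $0\le a\le2/\eta$ and $\ell(a,b)\le\zeta'$ imply $|a-b|\le\zeta$. Suppose $\|d\|_T^2\le\eps_1$, where $\eps_1=\beta\zeta'/(8L^2)$, and define
\[B=B_0\cup\{i:|h_i^*-\hh_i|>\zeta\}\cup\{i:V_i(0)+\|\xi_i\|_T^2>\zeta'\}.\]
For $\tau$ large and $\eps_0$ small, Markov's inequality gives $|B|\le\beta n$. For $i\notin B$, \eqref{eq:passive} gives $|d_i|\le\zeta$ throughout $[0,T]$. We write $d-\cL\xi=f+r$, with $f$ supported on $B$ and $r$ on $B^c$, and consider three cases.

\emph{Case $i\in B$.} By \eqref{eq:passive},
\[\|f_i\|_T\le\|d_i\|_T+\|\xi_i\|_T\le2\|\xi_i\|_T+\sqrt{2V_i(0)}.\]

\emph{Case $i\notin B$ and $\hh_i<0$.} Here $r_i=d_i=x_i\le\zeta$ and $g_i\ge\eta/2$. Therefore
\[\dot V_i\le d_i\xi_i-\frac\eta{2\zeta}d_i^2\le\frac\zeta\eta\xi_i^2-\frac\eta{4\zeta}d_i^2,\]
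which gives $\|r_i\|_T\le(2\zeta/\eta)\|\xi_i\|_T+\sqrt{2V_i(0)}$.

\emph{Case $i\notin B$ and $\hh_i>0$.} Here $g_i=0$ and $|x_i-\hh_i|\le2\zeta$. We have
\[\dot d_i=\hh_i(\xi_i+w_i-d_i),\qquad w_i=(x_i/\hh_i-1)(\xi_i-d_i),\]
so $r_i=(\cL w)_i+d_i(0)e^{-\hh_it}$. By \eqref{eq:passive}, $\|w_i\|_T\le(2\zeta/\eta)(2\|\xi_i\|_T+\sqrt{2V_i(0)})$. By \eqref{eq:ell}, $d_i(0)^2/(2\hh_i)\le2V_i(0)$. Hence
\[\|r_i\|_T\le(4\zeta/\eta)\|\xi_i\|_T+3\sqrt{V_i(0)}.\]

Summing over $i$, the hypotheses of Lemma \ref{lem:gain} hold with $a=3\la V(0)\ra^{1/2}$. Thus $\|d\|_T^2\le C\eps_0$, which is at most $\eps_1/2$ for small $\eps_0$. By continuity in $T$, this bound holds on the whole interval of existence.

By \eqref{eq:passive}, $\la V(t)\ra\le C\eps_0$ on that interval. At fixed $n$, this bounds $x(t)$ and $\dot x(t)$. So the solution is global, and $\int_0^\infty\|d\|^2<\infty$ forces $x(t)\to x^*$.

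Since $\ell$ is jointly convex, $\ell(m^*,\la x(t)\ra)\le\la V(t)\ra$. For small $\eps_0$ this gives $m^*/2\le\la x(t)\ra\le2m^*$. The composition $x/\la x\ra$ solves \eqref{eq:rep} from $y_0$, with a clock comparable to $t$. Its distance to $y^*$ is at most $C\|d\|$, and both claims follow.
\end{proof}

\subsection{Phase II: the flow}

\begin{lemma}\label{lem:drift}
There are constants $c,C>0$ such that the following holds for all sufficiently small $\eps$. Suppose $\cV\ni\hu$ is $\eps$-Gaussian, and $|\|\hu\|^2-q|$, $\|\hu-\hh_+\|$, and $\|h^*-\hh\|$ are at most $\eps$. Then for every $y\in\cS$,
\[\la y-y^*,F(y)\ra\le-c\|y-y^*\|^2+C\|y\|\big(\eps\|y\|+\dist(y,\cV)\big).\]
\end{lemma}

\begin{proof}
Write $y=\alpha x^*+w$ with $\la w,x^*\ra=0$. Then $0\le\alpha\le C\|y\|$ and $\|w\|\le\|y\|$. We have $F(y)=-\alpha(1+g)+(A-\Id)w$. Using $\la y-y^*\ra=0$ and $\la y^*,g\ra=0$, we obtain the identity
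\begin{equation}\label{eq:identity}
\la y-y^*,F(y)\ra=-\alpha\la y,g\ra-\|w\|^2+\la y,Aw\ra-\la y^*,Aw\ra.
\end{equation}

Put $e=\eps\|y\|+\dist(y,\cV)$. Let $w'$ be the projection of $w$ onto $\cV\cap\hu^\perp$. Since $\|x^*-\hu\|\le2\eps$, we have
\[\|w-w'\|\le\dist(w,\cV)+|\la w,\hu\ra|/\|\hu\|\le Ce.\]
The Gaussian variable $Y=G_{w'}$ is independent of $H$ in \eqref{eq:H}. It satisfies $\sE Y^2\le\sigma^2\|w\|^2$ and $\|Aw-Y\|\le Ce$. Also $\|h^*-H\|\le C\eps$. As $\sE[H_+Y]=0$, it follows that $|\la y^*,Aw\ra|\le Ce$.

Next apply Lemma \ref{lem:gauss}(c) with $X=y_I\ge0$. Replacing $H$ by $h^*$ and $q$ by $\|x^*\|^2$ costs at most $C\eps\|y\|^2$, so
\begin{align*}
\la y,Aw\ra&\le\frac\rho2\Big(\|y\|^2-2\alpha\la y,h^*\ra+\alpha^2\|x^*\|^2+\|w\|^2\Big)+C\|y\|e\\
&=\rho\big(\|w\|^2+\alpha\la y,g\ra\big)+C\|y\|e.
\end{align*}
Since $\alpha\la y,g\ra\ge0$ and $\|y\|\ge1$, the right side of \eqref{eq:identity} is at most $-(1-\rho)\|w\|^2+C\|y\|e$.

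Finally, $\la w\ra=1-\alpha m^*$ gives $y-y^*=w-\la w\ra y^*$. Hence $\|y-y^*\|\le(1+\|y^*\|)\|w\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
In this proof, constants may also depend on $K$, but not on $T$, $\eps$, or $\tau$. Let $T>1$ be a large constant chosen below, and let $b=b(T)$ be as in Lemma \ref{lem:flow}. Choose $\eps$ small enough for Lemma \ref{lem:drift}, with $\eps(b+\sqrt b)\le1$. Take any $\tau$ large enough that Propositions \ref{prop:exist} and \ref{prop:basin} apply, and that w.h.p.\ $\|\hu-\hh_+\|$ and $\|h^*-\hh\|$ are at most $\eps$. Append the queries of Lemma \ref{lem:flow} to $u_0,\ldots,u_\tau$, and let $\cV$ be the span of the combined sequence. W.h.p.\ the hypotheses of Lemma \ref{lem:drift} hold.

\emph{Decay of the distance.} Put $d=y-y^*$ and $U(s)=\KL(y^*\|y(s))=\la y^*\log(y^*/y)\ra$. Then $U\ge0$, $U(0)\le\|y^*\|^2+2\log K$, and $U'=\la d,F(y)\ra$. Integrating Lemma \ref{lem:drift} and using Lemma \ref{lem:flow},
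\begin{equation}\label{eq:intd}
c\int_0^T\|d\|^2\,ds\le U(0)+C\eps(b+\sqrt b)\le C.
\end{equation}

\emph{Decay of the entropy.} Let $S=\{i:y_i^*>0\}$. On $S$ we have $F(y^*)=\pi(y^*)$, and so
\[\frac d{ds}\log y=(A-\Id)d-\big(\pi(y)-\pi(y^*)\big).\]
Since $|\pi(y)-\pi(y^*)|\le C(\|d\|+\|d\|^2)$, \eqref{eq:intd} implies $\|P_S\log y(s)\|\le C(1+\sqrt s)$ for $s\le T$. For $i\in S$, considering separately $y_i\ge y_i^*/2$ and $y_i<y_i^*/2$ shows that
\[y_i^*\log(y_i^*/y_i)\le2|d_i|\big(1+y_i^*+|\log y_i|\big).\]
By Cauchy--Schwarz, $U(s)\le C(1+\sqrt s)\|d(s)\|$. By \eqref{eq:intd}, some $s_0\in[1,T]$ has $s_0\|d(s_0)\|^2\le C/\log T$. Hence $U(s_0)\le C/\sqrt{\log T}$.

Choose $T$ so that this is at most $\eps_0$. Proposition \ref{prop:basin}, applied from time $s_0$, and \eqref{eq:intd} show that w.h.p.\ $y(s)\to y^*$ and $\int_0^\infty\|d\|^2\le C$.

\emph{Removing the dependence on $\tau$.} Let $y_\infty$ be the limit of \eqref{eq:rep} started from the constant vector $1$. Define the vector $x^*$ of the theorem as $-y_\infty/\pi(y_\infty)$ if this is well defined, and as $0$ otherwise. It depends only on $A$. The argument above applies to this initial condition as well. So for every sufficiently large fixed $\tau$, w.h.p.\ $x^*$ equals the vector $h^*_+$ of Proposition \ref{prop:exist}. This proves (b) and the first claim of (a). It also gives $\|1+Ax^*-h_\tau\|\le C\rho^\tau$ w.h.p. Lemma \ref{lem:phase1} and $\tau\to\infty$ complete the proof of (a).

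\emph{The biomass.} By (a), $m^*\to1/\mu_c$ in probability. By (b), the coefficient $\mu+\pi(y(s))$ in \eqref{eq:mass} tends to $\mu-1/m^*$ as $s\to\infty$.

If $\mu<\mu_c$, this limit is negative w.h.p. Then $m(s)\to m^*/(1-\mu m^*)$, the time $t(s)$ tends to infinity, and $x=my$ has the stated limit. If $\mu>\mu_c$, the limit is positive w.h.p. Then $m(s)$ grows exponentially, and $t(\infty)=\int_0^\infty ds/m(s)$ is finite. This proves (c).
\end{proof}

\section{Proof for the unstable phase}\label{app:unstable}

Now $\sigma>\sqrt2$, so the root $\delta$ of \eqref{eq:delta} is negative. We show that no query sequence of bounded length finds an approximate equilibrium. The obstruction is the one that stops Bolthausen's iteration from converging beyond the de Almeida--Thouless line \cite{Bol14}.

\begin{lemma}\label{lem:noeq}
There is $\eps_*=\eps_*(\sigma)>0$ such that the span $\cV$ of any query sequence of fixed length satisfies w.h.p.
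\[\|v-(\kappa+Av)_+\|\ge\eps_*\|v\|\qquad\text{for all }v\in\cV\text{ and }\kappa\in\RR.\]
\end{lemma}

\begin{proof}
For standard Gaussians $Z,Z'$ with correlation $p\in[0,1]$, let $\psi(p)=\sigma^2\EE[(\delta+Z)_+(\delta+Z')_+]$. By the Hermite expansion, $\psi$ is increasing, with $\psi(1)=1$ and
\[\psi'(1)=\sigma^2\omega_0(\delta)=\omega_0(\delta)/\omega_2(\delta)>1.\]
Fix $p_*\in(0,1)$ with $\psi(p_*)<p_*$.

Use the vectors $e_j,z_j$ of Lemma \ref{lem:SE}, and let $\Pi_j$ be the projection onto $e_1,\ldots,e_j$. For a unit vector $c\in\RR^N$, put $p_j=c_1^2+\cdots+c_j^2$, $p_0=0$, and
\[u(c)=\sigma\Big(\delta+\sum_{i=1}^Nc_iz_i\Big)_+,\qquad u^{(j)}(c)=\EE[u(c)\mid\cG_j].\]
Fix $c$ and $0\le j<N$. Given $\cG_j$, the coordinates of $u(c)-u^{(j)}(c)$ are independent and centered, with variance at most $\sigma^2$. The vectors $e_1,\ldots,e_{j+1}$ are $\cG_j$-measurable. By Chebyshev's inequality and the law of large numbers,
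\begin{equation}\label{eq:lln}
\|\Pi_{j+1}(u(c)-u^{(j)}(c))\|\to0,\qquad\|u^{(j)}(c)\|^2\to\psi(p_j)
\end{equation}
in probability. W.h.p.\ the maps $u$ and $u^{(j)}$ are Lipschitz in $c$, with a constant independent of $n$. So \eqref{eq:lln} holds uniformly in $c$.

Suppose that a unit vector $v=\sum_jc_je_j$ and some $\kappa$ satisfy $\|v-(\kappa+Av)_+\|<\eps_*$. By Lemma \ref{lem:SE}, $\|(\kappa+Av)_+\|=\sigma\,\omega_2(\kappa/\sigma)^{1/2}+o(1)$, uniformly in $(c,\kappa)$. As $\omega_2'>0$, for small $\eps_*$ this forces $|\kappa-\sigma\delta|\le C\eps_*$, with $C=C(\sigma)$. Lemma \ref{lem:SE} then gives $\|v-u(c)\|\le C\eps_*$. By \eqref{eq:lln},
\[\sqrt{p_{j+1}}=\|\Pi_{j+1}v\|\le\sqrt{\psi(p_j)}+C\eps_*+o(1).\]
Choose $\eps_*$ so that $2C\eps_*<\sqrt{p_*}-\sqrt{\psi(p_*)}$. By induction $p_j\le p_*$ for all $j$, contradicting $p_N=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unstable}]
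Let $\cV$ be the span in Lemma \ref{lem:flow}. For $\bar y=(\kappa+A\bar y)_+\in\cE$ and $v\in\cV$, we have $\|\bar y\|\ge1$, and Lemma \ref{lem:noeq} gives
\[\eps_*(1-\|v-\bar y\|)\le\eps_*\|v\|\le\|v-(\kappa+Av)_+\|\le(1+L)\|v-\bar y\|.\]
Thus $\dist(\cE,\cV)\ge c'$, where $c'=\eps_*/(1+L+\eps_*)$. Consequently
\[\dist(y(s),\cE)^2\ge c'^2/2-\dist(y(s),\cV)^2.\]
Integrate over $[0,T]$, taking $\eps^2=c'^2T/4$ in Lemma \ref{lem:flow}. The theorem follows with $c=c'^2/4$.
\end{proof}

\section{Auxiliary lemma}\label{app:aux}

\begin{lemma}\label{lem:gauss}
Let $\sigma<\sqrt2$, and let $H,q,\phi,\rho$ be as in \eqref{eq:params}.
\begin{enumerate}[label=(\alph*)]
\item If $G$ is centered and jointly Gaussian with $H$, then $\EE[G^2\one\{H>0\}]\le\phi\,\EE G^2$.
\item If $H'$ has the law of $H$ and is jointly Gaussian with it, then $\EE(H_+-H_+')^2\le\phi\,\EE(H-H')^2$.
\item Let $Y$ be a centered Gaussian variable independent of $H$, and let $\alpha\ge0$. Let $X\ge0$ be square-integrable, with arbitrary dependence on $(H,Y)$. Then
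\[2\,\EE[XY]\le\rho\Big(\EE X^2-2\alpha\,\EE[XH]+\alpha^2q+\sigma^{-2}\EE Y^2\Big).\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $G=aZ+G'$ with $G'$ independent of $Z$. Since $\delta>0$,
\[\EE[Z^2\one\{Z>-\delta\}]=\phi-\delta e^{-\delta^2/2}/\sqrt{2\pi}\le\phi,\]
and the cross term vanishes.

(b) Let $p$ be the correlation of $H$ and $H'$, and let $a_k$ be the orthonormal Hermite coefficients of $z\mapsto(1+z/\delta)_+$. Then $\sum_kka_k^2=\phi/\delta^2$. The left side equals $2\sum_ka_k^2(1-p^k)$, which is at most $2(1-p)\phi/\delta^2=\phi\,\EE(H-H')^2$.

(c) The function $v\mapsto\EE(\alpha+\sqrt vZ)_+^2$ has derivative $\omega_0(\alpha/\sqrt v)$ for $v>0$. This is at most $\omega_0(\delta)=\phi$ when $v\ge\alpha^2/\delta^2$. As $\alpha H$ has mean $\alpha$ and variance $\alpha^2/\delta^2$,
\[\EE(\alpha H+Y/\rho)_+^2\le\alpha^2q+\phi\,\EE Y^2/\rho^2=\alpha^2q+\sigma^{-2}\EE Y^2.\]
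For $X\ge0$ and any real $a$, we have $2Xa-X^2\le a_+^2$. Apply this with $a=\alpha H+Y/\rho$, take expectations, and rearrange.
\end{proof}

\end{document}
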